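\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\hd}{\mathbb H^2}
\newcommand{\HR}{\mathbb H^2\times\mathbb R}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Area growth of two planes in $\HR$]{A minimal surface in $\HR$ with the area growth of two planes is a Scherk graph, a horizontal catenoid or a Saddle Tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected, properly immersed minimal surface in $\HR$ whose area grows less than that of three vertical planes is a vertical plane, an ideal Scherk graph, a horizontal catenoid or a Saddle Tower with four ends. No assumption is made on topology, stability, curvature or symmetry. We also show that quadratic area growth is equivalent to having a finite asymptotic boundary contained in finitely many vertical lines.
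\end{abstract}

\maketitle

\section{Introduction}

A recurring aim in the theory of minimal surfaces in $\HR$ is to recognize a surface from its behavior at infinity.

Hauswirth and Rosenberg \cite{HR} began the study of complete surfaces with finite total curvature. In that class, Pyo and Rodr\'\i guez \cite{PR} characterized the Scherk graph over an ideal quadrilateral. Hauswirth, Nelli, Sa Earp and Toubiana \cite{HNST} characterized the horizontal catenoids as the surfaces with two ends asymptotic to vertical planes. Sa Earp and Toubiana \cite{ST1} then proved that a stable annular end asymptotic to two vertical lines has finite total curvature, and so they could trade the curvature hypothesis in \cite{HNST} for stability of the ends. Further characterizations are due to Hauswirth, Menezes and Rodr\'\i guez \cite{HMR} and to Castro-Infantes and Rodr\'\i guez \cite{CIR}.

All these results concern surfaces of finite topology. They leave out the Saddle Towers of Morabito and Rodr\'\i guez \cite{MR}. The simplest of these have four vertical lines as finite asymptotic boundary, like a horizontal catenoid, but they have infinite genus.

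\smallskip

In this paper we classify all connected properly immersed minimal surfaces whose density at infinity is less than $3$ (Theorem \ref{main}). They are the vertical planes and the three kinds of surfaces just mentioned. In particular, such a surface either has total curvature $0$, $-2\pi$ or $-4\pi$, or is invariant under a vertical translation. Periodicity is a conclusion here, not a hypothesis.

The bound $3$ is sharp. The Scherk graphs over ideal hexagons, the Saddle Towers with six ends, and the $3$-noids of genus zero and one \cite{MR,P,CM} all have density $3$.

The hypothesis on area can be read off from the asymptotic boundary (Corollary \ref{cor} and Proposition \ref{area}). As a by-product, stability is not needed for the finiteness of the total curvature in \cite[Theorem 2.1]{ST1}.

\smallskip

In Euclidean space the corresponding statement is the Scherk uniqueness conjecture of Meeks. Meeks and Wolf \cite{MW} proved it for surfaces with an infinite symmetry group, and Bi \cite{Bi} has recently proved it in general. We use neither result. In $\HR$ there are no homotheties and no holomorphic Gauss map, and the list of examples is longer.

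\smallskip

The first half of the proof produces two planes of symmetry by Alexandrov reflection, as in \cite{S,MW,HNST}. We use a variant of the Alexandrov function of \cite{KKS}. The conjugate of a quarter of the surface is then bounded by a right-angled staircase in $\hd$, usually with infinitely many edges, and its horizontal flux across each finite edge vanishes. Euclidean zigzags of this kind appear in \cite{MW}.

The main point is Step \ref{s8}, a maximum principle for the \emph{midpoints} of the edges. If a geodesic supports the set of midpoints at one of them, we build a barrier out of Jenkins--Serrin graphs over right triangles. The barrier forces the flux across the corresponding edge to be nonzero, unless the surface is a Saddle Tower. Choosing an extremal edge is similar in spirit to the choice of an extremal gap in \cite{GK}, for particles in equilibrium on a line.

\section{Main theorem}

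We begin with notation and the examples. We write $\Pi:\HR\to\hd$ for the projection and $t$ for the height. On a surface with local unit normal $N$ we set $\nu=\langle N,\partial_t\rangle$. Areas are counted with multiplicity.

\begin{definition}
For a properly immersed surface $S$, let $I(S)$ be the set of $p\in\partial_\infty\hd$ such that $(p,t_0)\in\partial_\infty S$ for some $t_0\in\R$.
\end{definition}

Let $r$ be the distance to a point of $\HR$ and let $g$ be the metric. Then $g\le\Hess(r^2/2)\le(1+r)g$. Hence the monotonicity formula holds in its Euclidean form: for a minimal surface without boundary, or a stationary varifold, the area in the ball $B_R$ divided by $\pi R^2$ is nondecreasing.

\begin{definition}
The \emph{density at infinity} of a properly immersed minimal surface $M$ without boundary is
\[
\Theta(M)=\lim_{R\to\infty}\frac{\Area(M\cap B_R)}{\pi R^2}.
\]
It does not depend on the center, and it bounds the area ratio of every ball.
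\end{definition}

\begin{definition}\label{tower}
Let $T\subset\hd$ be a compact right triangle. We denote by $u_T$ the solution of the minimal graph equation on $T$ with values $0$ on the legs and $+\infty$ on the hypotenuse \cite{NR}. The conjugate of its graph extends by reflections to a connected, properly embedded, vertically periodic minimal surface, the \emph{Saddle Tower with four ends} associated to $T$ \cite[Theorem 1.1 and Remark 3.2]{MR}.
\end{definition}

The function $u_T$ is positive inside $T$ and smooth up to the open legs. The boundary of its graph contains the open vertical half-lines over the two ends of the hypotenuse. Rotation by $\pi$ about either half-line extends the graph across it as a smooth minimal surface \cite{ST2}.

The \emph{horizontal catenoids} are the annuli of \cite{MR,P}, called two ends model surfaces in \cite{HNST,ST1}. The \emph{ideal Scherk graph} is the minimal graph over an ideal quadrilateral with alternating boundary values $\pm\infty$ \cite{CR}. It is unique up to isometry.

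\begin{theo}\label{main}
Let $M$ be a connected minimal surface without boundary, properly immersed in $\HR$, with $\Theta(M)<3$. Then $M$ is embedded, and it is a vertical plane, an ideal Scherk graph, a horizontal catenoid or a Saddle Tower with four ends.
\end{theo}

Here is a version in terms of the asymptotic boundary.

\begin{coro}\label{cor}
Let $M$ be a connected minimal surface without boundary, properly immersed in $\HR$, such that $I(M)$ has at most five points. Assume that over some horodisk at each $p\in I(M)$, every horizontal horocycle centered at $p$ meets $M$ at most once, counting multiple points. Then $M$ is one of the surfaces of Theorem \ref{main}.
\end{coro}

We use Allard's compactness and regularity theorems and the constancy theorem \cite{Si}. We also use the following case of a theorem of White \cite{W}. If stationary integral varifolds converge, and their reductions mod $2$ are cycles, then these cycles converge in the flat topology to the reduction mod $2$ of the limit.

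The next lemma is the maximum principle of \cite[Theorem 3.1]{NST}. We include a short proof.

\begin{lemma}\label{hull}
Let $S$ be a properly immersed minimal surface with compact, possibly empty, boundary. Let $H$ be an open half-plane whose closure in $\hd\cup\partial_\infty\hd$ misses $I(S)\cup\Pi(\partial S)$. Then $S\cap(H\times\R)=\emptyset$.
\end{lemma}

\begin{proof}
Let $d$ be the distance to $\partial H$ on $H$, and suppose that $q\in S\cap(H\times\R)$. Put $\theta=(t-t(q))/A$ with $A>0$. The part of $S$ in $\overline H\times\R$ with $|\theta|\le\pi/2$ is compact. So $f=d+A\log\cos\theta$ attains an interior maximum, at a point where $d\ge d(q)$.

At that point the ambient gradient of $f$ is normal to $S$. This gives $|\nabla t|^2=\cos^2\theta$ and $\Delta d=\tanh d$. Since $t$ is harmonic, $\Delta f=\tanh d-1/A$. This is positive for large $A$, a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.} The proof has nine steps. Steps \ref{s1} and \ref{s2} use only that $\Theta=\Theta(M)$ is finite.

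\begin{step}\label{s1}
The set $I(M)=\{p_1,\dots,p_k\}$ is finite, and $M\subset\Omega\times\R$, where $\Omega$ is the closed convex hull of $I(M)$.
\end{step}

\noindent\emph{Proof of Step \ref{s1}.}
Let $H$ be an open half-plane and $q\in M\cap(H\times\R)$. On $M\cap(H\times\R)$ consider $u=\sinh d$, where $d$ is the distance to $\partial H\times\R$. It satisfies $\Delta u=(1+\nu^2)u\ge u$.

Let $r$ be the distance to $q$ and let $v=\exp(\frac14\sqrt{1+r^2})$. Then $\Delta v\le(\frac1{16}+\frac34)v<v$, so $u/v$ has no positive interior maximum. Hence for every $R$ there is $q_R\in M\cap\partial B_R(q)$ with $u(q_R)\ge u(q)e^{(R-1)/4}$.

For a suitable constant $C$, the ball of radius $R/4-C$ about $q_R$ lies in $(H\times\R)\cap B_{5R/4}(q)$. It contains area at least $\pi(R/4-C)^2$. Distinct points of $I(M)$ give disjoint half-planes of this kind, so $k\le25\,\Theta$. The inclusion follows from Lemma \ref{hull}. \qed

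\medskip

Lemma \ref{hull} excludes $k\le1$. If $k=2$, then $M$ is a vertical plane. From now on $k\ge3$, so $\Omega$ is an ideal polygon.

For each $i$ we take half-plane coordinates $(\xi,y)$ in which $p_i=\infty$ and the adjacent sides of $\Omega$ are $\xi=0$ and $\xi=1$. The \emph{cusp} at $p_i$ is $\mathcal C_i=\{0\le\xi\le1,\ y\ge y_0\}\times\R$, with $y_0$ large. We put $b=\log y$.

Since $M$ is a cycle mod $2$, its complement can be colored with two colors which change across $M$. Each of the $k$ components of $(\hd\setminus\Omega)\times\R$ has a single color. We call them the \emph{outer regions}.

\begin{step}\label{s2}
There are integers $m_i\ge1$ with $\sum m_i=2\Theta$, and this sum is even. If $m_i=1$, the two outer regions adjacent to $p_i$ have different colors. Moreover, for $y_0$ large, $M\cap\mathcal C_i$ is then a graph $\xi=\xi(y,t)$ whose tangent planes tend to $\operatorname{span}(\partial_y,\partial_t)$ as $y\to\infty$, uniformly in $t$.
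\end{step}

\noindent\emph{Proof of Step \ref{s2}.}
Let $\beta_n\to\infty$ and $\tau_n\in\R$. Apply to $M$ the isometries
\[
(\xi,y,t)\mapsto(e^{-\beta_n}\xi,\ e^{-\beta_n}y,\ t-\tau_n).
\]
A subsequence of the images converges to a stationary integral varifold supported in the plane $\{\xi=0\}$. This limit is an integer multiple of the plane.

Fix a smooth $\chi\ge0$ on $\R^2$ with compact support and integral $1$, and put
\[
\alpha_i(\beta,\tau)=\int_{M\cap\mathcal C_i}\chi(b-\beta,t-\tau).
\]
The distance from $\alpha_i$ to the integers tends to $0$ as $\beta\to\infty$, uniformly in $\tau$. Since $\alpha_i$ is continuous, it tends uniformly to a single integer $m_i$, which is the multiplicity of all the limits above. By monotonicity $m_i\ge1$, because $M$ has points arbitrarily deep in $\mathcal C_i$.

In $\mathcal C_i$ the distance to a fixed point is $\sqrt{b^2+t^2}+O(1)$. Integrating $\alpha_i$ over a half-disk gives
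\[
\Area(M\cap\mathcal C_i\cap B_R)=\tfrac12m_i\pi R^2+o(R^2).
\]
The rest of $M\cap B_R$ is covered by $O(R)$ unit balls. Thus $\sum m_i=2\Theta$.

By White's theorem, the outer regions adjacent to $p_i$ have different colors exactly when $m_i$ is odd. Going once around $\Omega$ shows that $\sum m_i$ is even. If $m_i=1$, the convergence above is smooth with multiplicity one by Allard's theorem, and the last assertion follows. \qed

\medskip

We now use $\Theta<3$. It follows that $\Theta=2$, and that the multiplicities are $(1,1,1,1)$ or $(2,1,1)$. We call a cusp \emph{simple} if its multiplicity is $1$.

\begin{step}\label{s3}
The surface $M$ is embedded. Every sequence of vertical translates of $M$ has a subsequence which behaves in one of two ways.
\begin{itemize}
\item[(a)] It converges smoothly, with multiplicity one, to a properly embedded minimal surface, possibly disconnected.
\item[(b)] We have $k=4$, and it converges to the union of the vertical planes over the two diagonals of $\Omega$. The convergence is smooth with multiplicity one away from their common line.
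\end{itemize}
\end{step}

\noindent\emph{Proof of Step \ref{s3}.}
Let $V$ be a varifold limit. It is stationary and integral, it is a cycle mod $2$, and its area ratios are at most $2$.

Suppose that its density is everywhere less than $2$. A tangent cone is a cone over a geodesic net in $\mathbb S^2$ \cite{AA}. The density bound gives edges of multiplicity one and vertices of degree at most $3$. The degrees are even, by White's theorem. So the net is a single great circle, and Allard's theorem gives (a).

Suppose instead that $V$ has density $2$ at a point $q$. Equality holds in the monotonicity formula, so the support of $V$ is a union of geodesic rays from $q$. These rays stay in $\Omega\times\R$. Hence $V$ is carried by the vertical half-planes joining the vertical line through $q$ to the $p_i$. Their multiplicities are the $m_i$, because $\alpha_i\to m_i$ uniformly in $\tau$.

Stationarity along the line gives $\sum m_iv_i=0$, where the $v_i$ are the distinct unit vectors at $\Pi(q)$ pointing to the $p_i$. Four unit vectors in a plane with zero sum form two opposite pairs. This forces $k=4$ and gives (b).

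For the constant sequence, (b) is impossible because $M$ is connected and analytic. So $M$ has no multiple points. \qed

\medskip

Given an oriented geodesic $\sigma\subset\hd$, we use Fermi coordinates $(x,\rho)$, where $x$ is arclength along $\sigma$ and $\rho$ is the signed distance to $\sigma$. The field $Y=\partial_x$ is Killing. Its \emph{orbits} are the curves on which $(\rho,t)$ is constant. We choose $\sigma$ as follows.
\begin{itemize}
\item If $k=4$, the diagonals of $\Omega$ meet at a point $o$. We take for $\sigma$ a bisector of their angles, with $x(o)=0$. The vertices are then at $x=\pm\lambda_0$, $\rho=\pm\infty$, for some $\lambda_0>0$.
\item If $k=3$, we let $\sigma$ run from the double vertex orthogonally through the opposite side, with $x=0$ on that side. We put $\lambda_0=0$.
\end{itemize}
In both cases $x\le\lambda_0$ on $M$. A \emph{chord} is a pair of distinct points of $M$ on one orbit, and its \emph{center} is the mean of their $x$-coordinates. Let $\Lambda\in[-\infty,\lambda_0]$ be the supremum of the centers.

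\begin{step}\label{s4}
The field $Y$ is transverse to $M$ on $\{x>\Lambda\}$. If $k=4$, then $\Lambda\le0$. If $k=3$, there are no chords.
\end{step}

\noindent\emph{Proof of Step \ref{s4}.}
The projection along orbits is injective on $M\cap\{x>\Lambda\}$. So the Jacobi field $\langle N,Y\rangle$ does not change sign on any component of this set. It cannot vanish identically on a component, since $x$ is bounded above on $M$. By the strong maximum principle it has no zero there. The same reasoning applies to any smooth limit of vertical translates of $M$.

Suppose that $\Lambda>0$ and $k=4$, or that $\Lambda>-\infty$ and $k=3$. Take chords $(q_n,q_n')$ with $x(q_n)>x(q_n')$ and with centers tending to $\Lambda$. Their $x$-coordinates are bounded.

If $\rho(q_n)$ is unbounded, then along a subsequence both points go deep into simple cusps. They cannot be in the same cusp. Indeed, there the direction of $Y$ tends to that of $\partial_\xi$, and $M$ is the graph given by Step \ref{s2}. So $k=4$ and the centers tend to $0$, a contradiction.

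Thus $\rho(q_n)$ is bounded. Translate $M$ vertically to $M_n$ so that the chords have height $0$, and apply Step \ref{s3}. We may assume that $q_n\to q$ and $q_n'\to q'$, where $q$ and $q'$ lie on one orbit and $x(q)+x(q')=2\Lambda$.

In case (b), every orbit meets the limit transversally at two points with opposite values of $x$, or meets it only at $x=0$. Since $\Lambda>0$, the point $q=q'$ is a regular point at which $Y$ is transverse. But smooth convergence with multiplicity one, together with $q_n\ne q'_n$, makes $Y$ tangent there. So we are in case (a), with a smooth limit $M_\infty$. Let $\mathcal R$ be the reflection $x\mapsto2\Lambda-x$.

\smallskip
\noindent\textbf{First case:} $q\ne q'$. Then $x(q)>\Lambda$. Near $q$, the surfaces $M_n$ and $M_\infty$ are graphs $x=f_n(\rho,t)$ and $x=f(\rho,t)$. By the definition of $\Lambda$ we have $x+f_n\le2\Lambda$ on $M_n$ near $q'$. So $x+f\le2\Lambda$ on $M_\infty$ near $q'$, with equality at $q'$. By the maximum principle, $\mathcal R$ maps a neighborhood of $q$ in $M_\infty$ into $M_\infty$.

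\smallskip
\noindent\textbf{Second case:} $q=q'$. Then $x(q)=\Lambda$ and $Y$ is tangent to $M_\infty$ at $q$. In suitable local coordinates $(\eta,\zeta)$ on the space of orbits, $M_n$ and $M_\infty$ are graphs $\zeta=G_n(x,\eta)$ and $\zeta=G(x,\eta)$, and $G_x=0$ at $q$. By transversality we may assume that $G_n$ and $G$ are strictly increasing in $x$ for $x\ge\Lambda$.

We claim that $G_n(\Lambda+\delta,\eta)\ge G_n(\Lambda-\delta,\eta)$ for small $\delta>0$. Otherwise there is $\delta'\in(0,\delta)$ with $G_n(\Lambda-\delta',\eta)=G_n(\Lambda+\delta,\eta)$, and this is a chord with center greater than $\Lambda$. The inequality passes to $G$. The Hopf boundary lemma at $q$ then shows that it is an equality.

\smallskip

In both cases $\mathcal R$ maps a component $M'$ of $M_\infty$, which has points with $x>\Lambda$, onto a component of $M_\infty$. In particular $\Lambda<\lambda_0$. By Lemma \ref{hull}, $I(M')$ contains a vertex of $\Omega$ with $x=\lambda_0$. Its mirror image must also be a vertex. But no vertex has $x=2\Lambda-\lambda_0$, a contradiction. \qed

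\begin{step}\label{s5}
We have $k=4$. Let $\sigma_1,\sigma_2$ be the two bisectors at $o$, with coordinates $x_1,x_2$ and Killing fields $Y_1,Y_2$. Then $M$ is symmetric about both planes $\{x_i=0\}$. For a suitable choice of $N$,
\begin{equation}\label{signs}
\langle N,Y_1\rangle>0\ \text{ on }M\cap\{x_1>0\},\qquad
\langle N,Y_2\rangle<0\ \text{ on }M\cap\{x_2>0\}.
\end{equation}
\end{step}

\noindent\emph{Proof of Step \ref{s5}.}
If $k=3$, the Jacobi field $J=\langle N,Y\rangle$ has no zero. We use the Liouville argument of \cite{BCN}. Since $\nu$ is also a Jacobi field, $\operatorname{div}(J^2\nabla(\nu/J))=0$. Hence
\[
\int_M\phi^2J^2|\nabla(\nu/J)|^2\le4\int_M\nu^2|\nabla\phi|^2
\]
for every compactly supported $\phi$. By quadratic area growth, logarithmic cutoffs give $\nu=cJ$ with $c$ constant. So $M$ is invariant under the flow of $\partial_t-cY$. Since $x$ is bounded above on $M$, we get $c=0$. Then $M$ is a vertical plane, a contradiction.

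Thus $k=4$. Step \ref{s4}, applied to both orientations of $\sigma_i$, shows that every chord has center $0$. The orbit of a point of $M$ deep in a cusp also crosses the mirror cusp. There it changes color, so it meets $M$. Hence the reflection in $\{x_i=0\}$ maps an open subset of $M$ into $M$, and therefore preserves $M$.

The forward $Y_i$-orbit of a point of $M\cap\{x_i>0\}$ does not meet $M$ again, and it ends in the outer region at the positive end of $\sigma_i$. The two regions obtained for $i=1,2$ are adjacent, so they have different colors. Together with transversality, this gives \eqref{signs}. \qed

\medskip

Being embedded and symmetric, $M$ meets both planes orthogonally. Let
\[
Q=M\cap\{x_1\ge0,\ x_2\ge0\}.
\]
This is a surface with corners. The corners are the points of $M$ on the axis $\{o\}\times\R$, and $\nu=\pm1$ there. By \eqref{signs}, $|\nu|<1$ elsewhere on $Q$.

There is at least one corner. Indeed, $M$ is connected and meets both planes, and we are about to see that $\partial Q$ is connected.

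\begin{step}\label{s6}
There is a harmonic conjugate $s$ of $t$ such that $t+is$ maps $Q$ homeomorphically onto the half-plane $\{s\ge0\}$, conformally away from the corners. The signs of $\nu$ at consecutive corners are opposite. On each arc of $\partial Q$ between consecutive corners, $\int\nu\,d\ell=0$.
\end{step}

\noindent\emph{Proof of Step \ref{s6}.}
Let $d_i$ be the horizontal distance to $\sigma_i$. In the open quadrant, $Y_1$ and $Y_2$ are positive multiples of $\nabla d_1$ and $\nabla d_2$ rotated by right angles in opposite senses. So by \eqref{signs}, every level curve of $t$ in the interior of $Q$ can be oriented so that $d_1$ and $d_2$ both increase strictly.

Followed backwards, such a curve stays in a compact set and ends on $\partial Q$. Followed forwards, it cannot approach $\partial Q$, so it enters the only cusp of the quadrant. That cusp contains exactly one level curve at each height. Hence each level set of $t$ in the interior of $Q$ is a single arc, running from $\partial Q$ to infinity.

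Away from the corners, $\nabla t$ is nonzero and tangent to $\partial Q$. So one level arc leaves each such boundary point. At a corner, the two symmetries give $t-t_j=\pm\operatorname{Re}z^{2l}$ in a conformal coordinate in which $Q$ is the first quadrant, and $l$ level arcs leave the corner. Therefore $l=1$, and $t:\partial Q\to\R$ is a homeomorphism.

Define $s$ by integrating $|\nabla t|$ along each level arc, starting from $\partial Q$. The form $*dt$ is closed and vanishes along $\partial Q$, so $s$ is conjugate to $t$. Since $|\nabla t|\to1$ in the cusp, $s$ maps each arc onto $[0,\infty)$. This proves the first assertion.

The color changes at each corner along the axis, so the signs of $\nu$ alternate. Finally, an arc between consecutive corners lies in a flat vertical plane which contains $N$. So the horizontal component of its unit tangent is $\pm\nu$, with a fixed sign. The arc begins and ends on the axis, and thus $\int\nu\,d\ell=0$. \qed

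\medskip

\noindent\textbf{Notation.} We use $(t,s)$ as coordinates on $Q$ and write $\nu=\tanh\omega$. The metric is $\cosh^2\omega\,(dt^2+ds^2)$, and
\[
\omega_{tt}+\omega_{ss}=\sinh\omega\cosh\omega\quad\text{for }s>0,
\]
see \cite{HST}.

Since $Q$ is simply connected, it has a conjugate minimal immersion $X^*=(F,s):Q\to\HR$. This immersion has the same metric and the same function $\nu$, and it maps the symmetry curves of $\partial Q$ to horizontal geodesics \cite{D,HST,MR}. The map $F$ is harmonic, $F_t\perp F_s$, $|F_t|=\cosh\omega$ and $|F_s|=|\sinh\omega|$. The Jacobian of $F$ has the sign of $\nu$.

Let $Z$ be the polygonal line $t\mapsto F(t,0)$. We denote its vertices by $z_j$, and the edge from $z_j$ to $z_{j+1}$ by $e_j$. If there is a first or a last edge, it is a geodesic ray.

\begin{step}\label{s7}
\textup{(a)} The line $Z$ turns through right angles, alternately left and right. Let $e$ be a finite edge, $n$ a unit normal of $e$ in $\hd$, and $\mu$ the inner conormal of $X^*$ along $e$. Then
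\begin{equation}\label{flux}
\int_e\langle\mu,n\rangle\,d\ell=0.
\end{equation}
\textup{(b)} As $s\to\infty$, $F(\cdot,s)$ converges uniformly to a unit speed geodesic $\Gamma$. There are a constant $C_0$ and numbers $a_l\in[l,l+1]$, $l\in\mathbb Z$, such that $\operatorname{dist}(F(a_l,s),\Gamma(a_l))\le C_0$ for all $s\ge0$.

\noindent\textup{(c)} The line $Z$ is simple, and its two ends converge to the two endpoints of $\Gamma$. The open right-angled sector $W_j$ at $z_j$, whose sides contain $e_{j-1}$ and $e_j$, does not meet $Z$.
\end{step}

\noindent\emph{Proof of Step \ref{s7}.}
(a) At a corner the tangent plane is horizontal and the angle of $Q$ is $\pi/2$. The image of this angle lies to the left or to the right of $Z$ according to the sign of $\nu$. Along an edge, $\langle\mu,n\rangle=\pm\nu$ with a fixed sign. So (a) follows from Step \ref{s6}.

(b) By the Keller--Osserman estimate \cite{O}, $\omega$ is bounded on $\{s\ge1\}$. There $|\omega|$ is a subsolution of $\partial_t^2+\partial_s^2-1$, so $|\omega|\le Ce^{-s}$. Hence $F(\cdot,s)$ converges uniformly. The maps $F(t,s+S)$ converge, as $S\to\infty$, to a harmonic map which is independent of $s$ and has unit speed in $t$. This is the geodesic $\Gamma$.

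Points of $Q$ deep in the cusp have $s>1$. So the region $\{l\le t\le l+1,\ s\le1\}$ of $M$ has diameter in $\HR$ bounded independently of $l$. Its area $\iint\cosh^2\omega\,dt\,ds$ is therefore uniformly bounded. We can thus choose $a_l$ so that $\int_0^1|\sinh\omega(a_l,s)|\,ds$ is uniformly bounded. This proves (b).

(c) Let $\gamma_j$ be the complete geodesic containing $e_j$. By (a), the edges $e_{j-1}$ and $e_{j+1}$ leave $\gamma_j$ on opposite sides. Call the corresponding open half-planes $B_j$ and $A_j$.

The edge $e_{j+1}$ is the common perpendicular of $\gamma_j$ and $\gamma_{j+2}$. So $\overline A_{j+2}\subset A_j$ and $\overline B_j\subset B_{j+2}$. Consequently all the edges after $e_j$ lie in $A_j\cup\{z_{j+1}\}$, and all those before it lie in $B_j\cup\{z_j\}$. Hence $Z$ is simple and misses $W_j=A_{j-1}\cap B_j$.

The distance from $\gamma_j$ to $A_{j+2l}$ is at least $|e_{j+1}|+|e_{j+3}|+\dots+|e_{j+2l-1}|$. Each end of $Z$ has infinite length, because $|F_t|\ge1$. So if there is no last edge, one of the two nested sequences $(A_{2l})$, $(A_{2l+1})$ shrinks to an ideal point. Thus the forward end of $Z$ converges in every case, and so does the backward end. By (b) the limits are the endpoints of $\Gamma$. \qed

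\begin{step}\label{s8}
Let $L$ be a geodesic bounding an open half-plane $H$ which misses $\Gamma$ and the midpoints of all the finite edges of $Z$. If some edge of $Z$ is a ray, assume also that $L$ and $\Gamma$ have no common ideal endpoint. If $L$ contains the midpoint of an edge, then $M$ is a Saddle Tower with four ends.
\end{step}

\noindent\emph{Proof of Step \ref{s8}.}
We construct a barrier, show that $X^*$ does not enter it, and then compare fluxes.

\smallskip
\noindent\textbf{Tents and flanks.} An edge which meets $H$ has exactly one vertex in $H$. It crosses $L$, and if it is finite it does so no later than its midpoint. So each vertex $z_j\in H$ is the apex of a compact right triangle $T\subset\overline H$, with legs on $e_{j-1}$ and $e_j$ and hypotenuse on $L$. We call $T$ a \emph{tent}. The set $Z\cap H$ is contained in the legs of the tents.

Rotating $T$ by $\pi$ about the two ends of its hypotenuse gives two triangles on the other side of $L$. We call them the \emph{flanks} of $T$.

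The interior and the open hypotenuse of $T$ lie in $W_j$, so they miss $Z$. The same holds for the flanks. Indeed, let $T'$ be the flank at the point $c=e_j\cap L$. Since $T\subset\overline B_j$, we have $T'\subset\overline A_j$. If $e_j$ is a ray, then $A_j$ misses $Z$ and we are done. Otherwise $c$ lies in the first half of $e_j$, so the apex of $T'$ lies on $e_j$. The second leg of $T'$ is perpendicular to $e_j$ at that apex, so $T'\subset\overline B_{j+1}$. Thus the interior and the open hypotenuse of $T'$ lie in $W_{j+1}$. The other flank is symmetric.

The ends of the hypotenuse of a tent lie on $Z$, and each of them belongs to only one tent. It follows that the hypotenuses of the tents are pairwise disjoint, and disjoint from the open hypotenuses of the flanks. Since $Z$ is proper, all these hypotenuses form a locally finite family in $L$.

Take Fermi coordinates $(x,\rho)$ along a geodesic orthogonal to $L$, with $H=\{x>0\}$. The signed distance $d$ to $L$ satisfies $\sinh d=\sinh x\cosh\rho$. Consider a right triangle with hypotenuse on $L$. Let $\rho_0$ be the smaller value of $\rho$ at the ends of the hypotenuse, and $\theta$ the angle at that end. At arclength $\ell$ along the adjacent leg,
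\[
\sinh\rho=\sinh\rho_0\cosh\ell+\cosh\rho_0\cos\theta\sinh\ell .
\]
In a right triangle $\tanh\ell<\cos\theta$, so this is strictly increasing in $\ell$. The other leg is symmetric. Hence the triangle has the form $\{0\le\pm x\le f(\rho)\}$ over its hypotenuse. Also $|d|<1$ on it, because the altitude of a right triangle onto its hypotenuse is less than $\operatorname{arcsinh}1$.

Define $G(\rho)$ to be $f$ over the hypotenuse of each tent. Over the hypotenuses of the flanks let it be the minimum of the corresponding functions $-f$, and elsewhere let it be $0$. We have shown that
\begin{equation}\label{below}
Z\subset\{x\le G(\rho)\}.
\end{equation}

\smallskip
\noindent\textbf{The barrier.} Define $\bar u$ on $H$ to be $u_T$ on each tent $T$ and $0$ elsewhere. Let $\mathcal B$ be the closure of the union of the open sets
\[
\{(p,h):p\in H,\ h>\bar u(p)\},\qquad
\{(p,h):p\in\operatorname{int}T',\ 0<h<u_{T'}(p)\},
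\]
where $T'$ ranges over the flanks. Then $d\ge-1$ on $\mathcal B$, and the points of $\mathcal B$ of height $0$ satisfy $x\ge G(\rho)$.

The key property of $\mathcal B$ is the following.
\begin{itemize}
\item[$(*)$] Through every boundary point $(p,h)$ of $\mathcal B$ with $h>0$ passes a smooth minimal disk, one closed side of which is locally contained in $\mathcal B$.
\end{itemize}
If $p\notin L$, the point lies on the graph of $u_T$ or $u_{T'}$ over the interior of a tent or a flank, and we take that graph. If $p\in L$ is on no tent, we take $L\times\R$. Over the open hypotenuse of a tent there are no points of $\mathcal B$.

There remains the case where $p$ is an end of the hypotenuse of a tent $T$. Let $T'$ be the flank at $p$. The graphs of $u_T$ and $u_{T'}$ are exchanged by the rotation about $\{p\}\times\R$. So they join along this line to form a smooth minimal surface, as recalled after Definition \ref{tower}. One of its sides consists locally of the points above the first graph, the points over $H\setminus T$, the points over the hypotenuse of $T'$, and the points below the second graph. This side lies in $\mathcal B$, which proves $(*)$.

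We use $(*)$ as follows.
\begin{itemize}
\item[$(**)$] Let a connected minimal surface without boundary be immersed in $\{h>0\}\setminus\operatorname{int}\mathcal B$. If it meets $\mathcal B$, it is contained in $\mathcal B$.
\end{itemize}
Indeed, the contact set is closed, and it is open by $(*)$ and the maximum principle.

\smallskip
\noindent\textbf{Sliding.} Let $\varphi_\lambda$ be the isometry $x\mapsto x-\lambda$, and put $X_\lambda=\varphi_\lambda\circ X^*$. Fix $\varepsilon>0$. We claim that there are arbitrarily large rectangles $D=[a_{-l},a_l]\times[0,S]$ such that
\[
X_\lambda(\partial D)\cap\mathcal B=\emptyset\quad\text{for all }\lambda\ge\varepsilon .
\]

On the bottom side this follows from \eqref{below}.

For the lateral sides, recall that $x\le0$ on $\Gamma$. As $|t|\to\infty$ we have $|x|+|\rho|\to\infty$ along $\Gamma(t)$. So $d(\varphi_\lambda\Gamma(t))\to-\infty$, uniformly in $\lambda\ge\varepsilon$. By Step \ref{s7}(b), for $l$ large the lateral sides are mapped into $\{d<-1\}$, whatever the value of $S$.

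Now fix $l$. We have $d\le-\varepsilon$ on $\varphi_\lambda\Gamma$, so for $S$ large the top side is mapped into $\{d\le-\varepsilon/2\}$. Its image stays in a bounded range of $\rho$, independent of $\lambda$ and $S$. Only finitely many flanks meet this range, and each $u_{T'}$ is bounded on $T'\cap\{d\le-\varepsilon/2\}$. So for $S$ large the top side passes above $\mathcal B$. This proves the claim.

For $\lambda$ large, $X_\lambda(D)\subset\{d<-1\}$ misses $\mathcal B$. Suppose that $X_\lambda(D)$ meets $\mathcal B$ for some $\lambda\ge\varepsilon$, and take the largest such $\lambda$. Then $X_\lambda(D)$ misses $\operatorname{int}\mathcal B$, and the contact occurs in the interior of $D$. By $(**)$ we get $X_\lambda(D)\subset\mathcal B$, contrary to the claim. Since $\varepsilon$ and $D$ are arbitrary,
\begin{equation}\label{avoid}
X^*(Q)\cap\operatorname{int}\mathcal B=\emptyset .
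\end{equation}

\smallskip
\noindent\textbf{Comparison of fluxes.} Let $e$ be an edge whose midpoint $c$ is on $L$. It is not contained in $L$, for otherwise one of the two adjacent edges would lie in $H$ except for its vertex. So one half of $e$ is a leg of a tent $T$, and the other half is a leg of the flank $T'$ at $c$. Let $n$ be the unit normal of $e$ pointing away from $T$. It points into $T'$.

For $p$ in the open leg of $T$ on $e$, let $p'\in e$ be the point symmetric to $p$ about $c$, and put
\[
\kappa(p)=(1+|\nabla u_T(p)|^2)^{-1/2}.
\]
The conormal $\mu$ is orthogonal to $e$ and has positive vertical component. By \eqref{avoid}, at $p$ it must point into $T$ and not above the graph of $u_T$. At $p'$ it cannot point below the graph of $u_{T'}$. That is,
\[
\langle\mu(p),n\rangle\le-\kappa(p),\qquad\langle\mu(p'),n\rangle\le\kappa(p).
\]
We integrate and add these inequalities. By \eqref{flux}, both are equalities everywhere.

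So near $p$ the surface $X^*$ is a vertical graph over $T$ which lies below the graph of $u_T$ and is tangent to it along the leg. By the Hopf boundary lemma the two graphs coincide near $p$.

A minimal surface is determined up to isometry by its conjugate. Hence an open subset of $M$ is congruent to an open subset of the Saddle Tower associated to $T$. Both surfaces are connected, analytic and properly embedded, so they are congruent. \qed

\begin{step}\label{s9}
If $M$ is not a Saddle Tower with four ends, then it is an ideal Scherk graph or a horizontal catenoid.
\end{step}

\noindent\emph{Proof of Step \ref{s9}.}
Suppose that some midpoint is not on $\Gamma$. In the Klein model the midpoints accumulate only at the endpoints of the chord $\Gamma$. So on one side of $\Gamma$ there is a midpoint at maximal positive Euclidean distance from $\Gamma$. The chord through it parallel to $\Gamma$ satisfies the hypotheses of Step \ref{s8}, a contradiction. Hence all the midpoints lie on $\Gamma$.

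If no edge is a ray, Step \ref{s8} applies with $L=\Gamma$, again a contradiction. So we may assume that $e_0$ is a ray ending at $z_1$.

Suppose that $e_1$ and $e_2$ are both finite, with midpoints $c_1,c_2\in\Gamma$. The geodesic $\gamma_2$ crosses $\Gamma$ transversally at $c_2$, because $c_1\notin\gamma_2$. The rotation by $\pi$ about $c_1$ preserves $\Gamma$ and maps $\gamma_2$ to $\gamma_0$. So $\gamma_0$ crosses $\Gamma$ transversally. This is impossible, since $\gamma_0$ and $\Gamma$ have a common ideal endpoint. Therefore $Q$ has one or two corners.

\smallskip
\noindent\textbf{First case:} one corner. Then $M$ is made of four quadrants and is simply connected. Its Gauss curvature $K=-\nu^2-|A|^2/2$ is nonpositive, and it is negative at the corner. The intrinsic disk $D_r$ has area at most $2\pi r^2$, and the length of $\partial D_r$ has derivative $2\pi-\int_{D_r}K$. Hence $-2\pi\le\int_MK<0$. The total curvature is a multiple of $2\pi$ \cite{HR}, so it equals $-2\pi$. By \cite{PR}, a complete minimal surface with this total curvature is an ideal Scherk graph.

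\smallskip
\noindent\textbf{Second case:} two corners. The compact arc of $\partial Q$ lies in one plane of symmetry, say $\{x_1=0\}$, and the two unbounded arcs lie in the other. So $M\cap\{x_1\ge0\}$ is a properly embedded annulus with compact boundary. It is stable by \eqref{signs}, and its finite asymptotic boundary lies in two vertical lines. The same holds for its mirror image. By \cite[Corollary 2.1]{ST1}, a complete connected oriented minimal surface with two such ends is a horizontal catenoid.

This completes Step \ref{s9} and the proof of Theorem \ref{main}. \qed

\bigskip

\noindent\emph{Proof of Corollary \ref{cor}.}
By Proposition \ref{area} below, $\Theta(M)$ is finite, so Steps \ref{s1} and \ref{s2} apply. We may assume that $k\ge3$. In each cusp $M$ is a graph along the Killing field $\partial_\xi$. As in Step \ref{s4} it is transverse to this field, hence stable.

By the curvature estimates of \cite{RST}, the convergence in Step \ref{s2} is smooth. So deep in $\mathcal C_i$ each horizontal horocycle meets $M$ in $m_i$ points. Thus every $m_i$ equals $1$, and $\Theta(M)\le5/2$. \qed

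\section{Appendix}

The proof of the next proposition adapts the method of universal superharmonic functions of Collin, Kusner, Meeks and Rosenberg \cite{CKMR}.

\begin{prop}\label{area}
Let $M$ be a minimal surface properly immersed in $\HR$, with compact, possibly empty, boundary. Then $\Area(M\cap B_R)=O(R^2)$ if and only if $I(M)$ is finite. If $I(M)$ is finite and $M$ has finite topology, then $M$ has finite total curvature.
\end{prop}

\begin{proof}
If the area growth is quadratic, the argument of Step \ref{s1}, with half-planes chosen away from $\partial M$, shows that $I(M)$ is finite.

Conversely, assume that $I(M)$ is finite, and fix $o\in\hd$. For each $p\in I(M)$ take half-plane coordinates $(\xi,y)$ with $p=\infty$ and $o=(0,1)$. By Lemma \ref{hull}, $\Pi(M)$ lies in the union of a compact \emph{core} and disjoint cusps $\{|\xi|\le c,\ y\ge y_0\}$, where $y_0\ge e^3$.

Let $b$ be a smooth function on $\hd$ equal to $\log y$ in each cusp. Let $d$ be the distance to $o$, and put
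\[
r=\sqrt{b^2+t^2},\qquad v=\log(2\cosh d),\qquad
\psi=\log r-\frac1r-\frac{Av}{r^2}.
\]
On $M$, the function $r$ is proper and differs from the distance to $(o,0)$ by a bounded amount, and $\psi=\log r+o(1)$. On $\hd$ we have $\Hess v=g-dv\otimes dv$, so $\Delta v\ge\cosh^{-2}d$ on $M$.

Over the core $\Delta v\ge c_1>0$. There
\[
\Delta\psi\le(C-Ac_1)r^{-2}+O(r^{-3}),
\]
with $C$ independent of $A$. We fix $A>0$ so that $\Delta\psi\le-r^{-2}$ over the core for large $r$.

Over a cusp put $\delta=1-\langle N,y\partial_\xi\rangle^2$. Then $\Delta b=-\delta$ and $|\nabla r|^2\ge1-\delta$. Consider
\[
f(b,t)=\log r-1/r-Ab/r^2 .
\]
In the $(b,t)$-plane its Laplacian is $-r^{-3}$. For large $r$ its Hessian has norm at most $2r^{-2}$, and $f_b\ge(b-A)r^{-2}$. Hence on $M$
\[
\Delta f\le-r^{-3}+(2+A-b)\,\delta\,r^{-2}.
\]
The function $v-b=\log(1+(1+\xi^2)/y^2)$ and its gradient are $O(e^{-b})$. So
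\[
\Delta\big((v-b)r^{-2}\big)=(\Delta v+\delta)r^{-2}+O(e^{-b}r^{-3}).
\]
Since $\Delta v\ge c_2e^{-2b}$ and $b\ge3$, we obtain for large $r$
\[
\Delta\psi\le-r^{-3}-\delta r^{-2}-Ac_2e^{-2b}r^{-2}+C'e^{-b}r^{-3}\le-\delta r^{-2}.
\]
Also $|\nabla\psi|^2\ge(1-\delta)r^{-2}-O(r^{-3})$ over the cusp.

Thus, outside a compact subset of $M$,
\[
\Delta\psi\le0,\qquad|\nabla\psi|^2-\Delta\psi\ge\tfrac12r^{-2}.
\]
The flux $\int_{\{\psi=a\}}|\nabla\psi|$ is therefore nonnegative and nonincreasing for large $a$. By the coarea formula and the divergence theorem, the integral of $|\nabla\psi|^2-\Delta\psi$ over $\{a<\psi<a+1\}$ is bounded independently of $a$. So this set has area $O(e^{2a})$, and the area growth is quadratic.

Finally, intrinsic balls lie in extrinsic balls of the same radius, and $K\le0$. On a complete surface of finite topology with $K\le0$ and $\int K=-\infty$, the area of intrinsic balls grows faster than quadratically \cite[Chapter 5]{SST}. This proves the last assertion.
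\end{proof}

\end{document}
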